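# Amenability and critical exponents without curvature assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let an acylindrically hyperbolic group $G$ act properly on a proper geodesic metric space, cocompactly or with a growth gap at infinity. We prove that a subgroup has the same critical exponent as $G$ if and only if it is co-amenable, and that $G$ has purely exponential growth. No curvature or contraction hypothesis is made on the space. The results apply to every Cayley graph of a finitely generated acylindrically hyperbolic group, to closed rank one manifolds, and to Teichmüller space.

## 1. Introduction

A *length function* on a group $G$ is a function $|\cdot|:G\to[0,\infty)$ such that $|1|=0$, $|g^{-1}|=|g|$, $|gh|\le |g|+|h|$, and the balls $B_R=\{g:|g|\le R\}$ are finite. The main example is $|g|=d_X(o,go)$ for a proper isometric action on a proper geodesic space $X$. For $A\subset G$ put
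$$\delta(A)=\limsup_{R\to\infty}\frac1R\log\#(A\cap B_R),\qquad \delta=\delta(G).$$
A *mean* on a set is a finitely additive probability measure defined on all subsets. A subgroup $H$ is *co-amenable* if $G/H$ has a $G$-invariant mean. For normal $H$, this says that the group $G/H$ is amenable. The amenability problem asks when $\delta(H)=\delta(G)$ is equivalent to co-amenability of $H$.

For a nonempty compact $K\subset X$, let $E_K$ be the set of $g\in G$ such that some geodesic from $K$ to $gK$, possibly a point, meets $GK$ only at its endpoints. Call the action *strongly positively recurrent* (SPR) if $\delta(E_K)<\delta<\infty$ for some $K$. When $\delta$ is finite, this follows from each of the variants of the condition in [ACT, Ya, CDST]. It holds for cocompact actions of groups of exponential growth, since $E_K$ is finite when $GK=X$.

### Previous results

Grigorchuk [Gr] and Cohen [Coh] proved the equivalence for normal subgroups of free groups. Brooks [Br] and Stadlbauer [St] proved it for classes of Kleinian groups, and Roblin [Ro] showed that amenable quotients give equality in CAT($-1$) spaces. Dougall and Sharp [DS] proved the equivalence for normal subgroups of convex cocompact groups in pinched negative curvature. Following [CDS], the strongest result is due to Coulon, Dougall, Schapira and Tapie [CDST]: the equivalence holds for all subgroups if the action is SPR and **$X$ is Gromov hyperbolic**.

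For acylindrically hyperbolic groups acting on other spaces, there are partial results in one direction. Coulon [Cou] proved equality for normal co-amenable subgroups when the action has a strongly contracting element. For arbitrary word metrics, Ding and Yang [DY1] proved equality for confined subgroups (with a non-degenerate confining set) whose Schreier graphs grow subexponentially. They record as open whether equality characterizes amenability.

Purely exponential growth, $\#B_R\asymp e^{\delta R}$, was known for SPR actions with a strongly contracting element [Ya]. For arbitrary word metrics, [DY1] gives $\#B_R\le e^{\delta R+\kappa(R)}$ with a controlled sublinear function $\kappa$, which is logarithmic for mapping class groups. Purely exponential growth is listed as open in [DY1, DY2], even for mapping class groups.

### New results

We remove the hypothesis on the geometry of $X$. We assume only that the abstract group $G$ is acylindrically hyperbolic [Os]. This class contains the non-elementary hyperbolic and relatively hyperbolic groups, mapping class groups, $\mathrm{Out}(F_n)$, and fundamental groups of closed rank one manifolds. The action witnessing acylindrical hyperbolicity need not be related to $X$.

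**Theorem A.** *Let $G$ be an acylindrically hyperbolic group with a proper, isometric, SPR action on a proper geodesic metric space. For every subgroup $H\le G$,*
$$\delta(H)=\delta(G)\iff H\text{ is co-amenable in }G.$$
*More generally, let $Z$ be a nonempty countable $G$-set with stabilizers $G_p$.*

1. *If $Z$ has an invariant mean, then $\sup_{p\in Z}\delta(G_p)=\delta$.*
2. *Otherwise there are $C,\varepsilon>0$ such that $\#\{x\in B_R:xp=p'\}\le Ce^{(\delta-\varepsilon)R}$ for all $p,p'\in Z$ and $R\ge0$.*

**Theorem B.** *Under the same hypotheses, there is $C\geq 1$ such that $C^{-1}e^{\delta R}\le\#B_R\le Ce^{\delta R}$ for all $R\ge0$.*

Theorem A(1) and the upper bound in Theorem B hold for *every* length function on $G$, with no SPR assumption.

Neither hypothesis can be dropped from the equivalence. Counterexamples without SPR are given in [CDST]. In $F_2\times F_2$ with the standard generators, each factor has full exponent and is not co-amenable.

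The first corollary extends the closed geodesic theorem of [DS] to arbitrary Riemannian metrics.

**Corollary C.** *Let $M$ be a closed Riemannian manifold with acylindrically hyperbolic fundamental group, and let $M'$ be a connected regular cover. Count free homotopy classes of loops in $M$ by the length of a shortest closed geodesic in the class. The classes that lift to loops in $M'$ have the same exponential growth rate as all classes if and only if the deck group is amenable.*

Say that $G$ has a *growth gap* if $\sup\{\delta(H):[G:H]=\infty\}<\delta$. It has *property (FM)* if every countable $G$-set with an invariant mean has a finite orbit. Property (T) implies (FM).

**Corollary D.** *Under the hypotheses of Theorem A, $G$ has a growth gap if and only if it has property (FM). In particular, $\mathrm{Out}(F_n)$ with $n\ge5$ has a growth gap in every word metric.*

So for finitely generated acylindrically hyperbolic groups, having a growth gap does not depend on the generating set. Skenderi and Yehuda [SY], answering a question of Li and Wise, showed that this independence fails for general groups and holds for hyperbolic groups.

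**Corollary E.** *Let $G$ be the mapping class group of a closed orientable surface of genus $g\ge2$, acting on Teichmüller space or on the Cayley graph of any finite generating set. There is $\varepsilon>0$ such that $\delta(H)\le\delta-\varepsilon$ whenever the image of $H$ in $\mathrm{Sp}(2g,\mathbb Z)$ has infinite index. In particular, the Torelli group is exponentially negligible in balls.*

Ding and Yang [DY2] reduced a conjecture of Antolín and Ciobanu [AC] to purely exponential growth. Theorem B completes its proof.

**Corollary F.** *The conjugacy growth series of a finitely generated acylindrically hyperbolic group is transcendental over $\mathbb Q(z)$, for every finite symmetric generating set.*

### Method and credits

An action on a quasi-tree attaches two disjoint "branches" to elements of $G$ (§2). These satisfy inequalities like those for dyadic intervals, uniformly over all finite measures (§3). A weak type inequality gives Theorem A(1) and the upper growth bound (§4). An entropy inequality and a Bessel inequality show that twisted Poincaré sums grow sublinearly (§5). Geodesics in $X$ are used only in §6, to turn this into an exponential gap.

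The twisted Poincaré series, and the plan of producing a constant Radon–Nikodym derivative in an ultrapower, come from [CDST]. The use of an invariant mean in §4 is inspired by [Ro]. Lemma 3.1(b) is related to the "magic lemmas" used in percolation [Hu, CS], and Lemma 6.2 is analogous to Hutchcroft's operator criterion [Hu]. The averages in Lemma 5.3 are modelled on the usual proof of boundary amenability for hyperbolic groups. Lemma 2.1 is a classical argument from the theory of ends.

From now on $G$ is acylindrically hyperbolic and carries a length function. In particular $G$ is countable.

## 2. Branches

An isometric action is *acylindrical* if for each $\epsilon$ there are $R_\epsilon,N_\epsilon$ such that, for any two points at distance at least $R_\epsilon$, at most $N_\epsilon$ elements move both by at most $\epsilon$. We use the following results.

* (Balasubramanya [Ba].) $G$ has a possibly infinite generating set whose Cayley graph $Y$ is quasi-isometric to a tree, and such that the action on $Y$ is acylindrical and non-elementary.
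* (Osin [Os, Theorem 1.1 and Lemma 7.1].) For such an action, every infinite normal subgroup, including $G$, contains two loxodromic elements with disjoint pairs of endpoints.

Let $d$ be the metric of $Y$. Call $r(x)=d(1,x)$ the *level* of $x$. No relation between $r$ and $|\cdot|$ is assumed.

A *boundary edge* of $A\subset G$ is an edge of $Y$ with exactly one endpoint in $A$. For an integer $k\ge 0$, call $A$ a *$k$-cut* if both endpoints of every boundary edge have level at most $k$. Then $G\setminus A$ is a $k$-cut, and $gA$ is a $(k+r(g))$-cut. A *cut* is a $k$-cut for some $k$.

**Lemma 2.1.** *Let $A$ be a $k$-cut and $A'$ a $k'$-cut. Suppose that $r(x)>k+k'$ and $x^{-1}\notin A'$. Then $xA'\subset A$ if $x\in A$, and $xA'\cap A=\varnothing$ if $x\notin A$.*

*Proof.* Replacing $A$ by its complement if necessary, assume $x\notin A$. The $d$-balls $U$ of radius $k$ about $1$ and $U'$ of radius $k'$ about $x$ are connected and disjoint. The ball $U'$ contains $x$ and no boundary edge of $A$, so it misses $A$. Likewise $U$ misses $xA'$. A boundary edge of $A\cap xA'$ would lie in $U$ or in $U'$, and both balls miss $A\cap xA'$. So this set has no boundary edge. It does not contain $1$ and $Y$ is connected, so it is empty. ∎

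**Proposition 2.2.** *There are integers $k,N$, a $k$-cut $D$ with $1\notin D$, and elements $b,w,f_0,f_1\in G$ with the following properties. Put*
$$G^+=\{x\in G:1\notin xD\},$$
*and call $D_x^i=xf_iD$, for $i=0,1$, the branches of $x\in G^+$.*

* **(P1)** *The sets $f_0D$ and $f_1D$ are disjoint subsets of $D$. Moreover $w(G\setminus D)\subset f_0D$ and $G=G^+\cup G^+b$.*
* **(P2)** *If $x\in G^+$, $g\in G$ and $r(x)>r(g)+2k$, then $gx\in G^+$, and $xD$ is contained in or disjoint from $gD$.*
* **(P3)** *For each $l$, every point of $G$ lies in a branch of at most $N$ elements of $G^+$ of level $l$.*

*The elements $b,w,f_0,f_1$ can be chosen in any given infinite normal subgroup.*

*Proof.* Choose loxodromic elements $a,b$ in that subgroup with disjoint pairs of endpoints. Fix a quasi-isometry from $Y$ to a tree. The images of the sequences $a^{\pm m}$, $b^{\pm m}$ converge to four distinct ends. These ends lie in distinct components of the complement of a large ball about the image of $1$.

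Let $U_a^\pm,U_b^\pm\subset G$ be the preimages of these components. They are disjoint and omit $1$. They are cuts, because the endpoints of a boundary edge map within a bounded distance of the removed ball. By Lemma 2.1, for all large $m$,
$$a^{\pm m}(G\setminus U_a^\mp)\subset U_a^\pm,\qquad b^{\pm m}(G\setminus U_b^\mp)\subset U_b^\pm.$$
Replace $a,b$ by powers so that this holds for all $m\ge1$. Let $D=U_a^+$, and fix $k\ge1$ such that $D$ is a $k$-cut. Put
$$f_0=a^mb,\qquad f_1=a^mb^{-1},\qquad w=f_0aba^{-1},$$
with $m$ so large that $r(f_i)\ge R_{8k}$ for $i=0,1$.

(P1) The sets $f_0D\subset a^mU_b^+$ and $f_1D\subset a^mU_b^-$ are disjoint and lie in $D$. Also
$$aba^{-1}(G\setminus D)\subset abU_a^-\subset aU_b^+\subset D.$$
Finally, if $x\notin G^+$ then $x^{-1}\in D$. Hence $bx^{-1}\notin D$, that is, $xb^{-1}\in G^+$.

(P2) The $d$-ball of radius $r(g)$ about $1$ contains no boundary edge of $xD$. Thus $g^{-1}\notin xD$, which says that $gx\in G^+$. The second assertion is Lemma 2.1 with $A=gD$ and $A'=D$.

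(P3) Fix $z\in G$, an index $i$, and a geodesic $\gamma$ in $Y$ from $1$ to $z$. Suppose $x\in G^+$, $r(x)=l$ and $z\in xf_iD$. The geodesic starts outside $xD$. Let $t\le t'$ be the integer times at which it first enters $xD$ and $xf_iD$. Then
$$d(\gamma(t),x)\le k,\qquad d(\gamma(t'),xf_i)\le k.$$
It follows that $|t-l|\le k$ and $|t'-l-r(f_i)|\le3k$. So any two such elements $x,\tilde x$ satisfy $d(x,\tilde x)\le4k$ and $d(xf_i,\tilde xf_i)\le8k$. In other words, $x^{-1}\tilde x$ moves both $1$ and $f_i$ by at most $8k$. We may take $N=2N_{8k}$. ∎

Put $L=2k+1+\max_i r(f_i)$. By (P2) we have the following nesting property.

* **(P4)** *If $x,y\in G^+$ and $r(y)\ge r(x)+L$, then a branch of $x$ that meets a branch of $y$ contains both branches of $y$.*

Distinct positive words of the same length in $f_0,f_1$ send $D$ to disjoint sets. Hence $\delta>0$.

Let $\Omega$ be the closure of the image of $G$ in $\{0,1\}^G$ under the equivariant map $z\mapsto(\mathbf 1_{gD}(z))_{g\in G}$. It is a compact metrizable $G$-space. We also write $gD$ for the clopen subset of $\Omega$ on which the coordinate $g$ equals $1$. A finite Boolean combination of translates of $D$ is empty in $\Omega$ exactly when it is empty in $G$. So (P1)–(P4) also hold in $\Omega$. We regard measures on $G$ as measures on $\Omega$ by pushing them forward.

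## 3. Inequalities valid for every measure

Let $\tau$ be a finite Borel measure on $\Omega$, of total mass $\|\tau\|$. For $x\in G^+$ put
$$q(x)=\min\{\tau(D_x^0),\tau(D_x^1)\},$$
and let $\Lambda_x$ be a branch attaining the minimum. When $q(x)>0$, define
$$\varphi_x=q(x)\sum_{i=0,1}\frac{\mathbf 1_{D_x^i}}{\tau(D_x^i)}.$$
Then $0\le\varphi_x\le1$ and $\int\varphi_x\,d\tau=2q(x)$. For a function $J$, write $J_x^i$ for its $\tau$-average over $D_x^i$.

**Lemma 3.1.** *Let $t>0$, and let $x$ range over $G^+$.*

*(a) Each point of $\Omega$ lies in $\Lambda_x$ for at most $LN$ elements $x$ with $t\le q(x)<2t$.*

*(b) $\#\{x:q(x)\ge t\}\le 2LN\|\tau\|/t$.*

*(c) If $t\le\|\tau\|$, then $\sum_{q(x)\ge t}\varphi_x(\xi)\le LN\log_2(\|\tau\|/t)$ for every $\xi\in\Omega$.*

*(d) For real $J\in L^2(\tau)$, we have $\sum_{q(x)>0}q(x)\,|J_x^0-J_x^1|^2\le2LN\|J\|_2^2$.*

*Proof.* (a) If $\Lambda_x$ meets $\Lambda_y$ and $r(y)\ge r(x)+L$, then (P4) gives $q(x)\ge2q(y)$. So the elements in question occupy at most $L$ consecutive levels. Apply (P3).

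(b) Integrating (a) gives $\#\{x:t\le q(x)<2t\}\le LN\|\tau\|/t$. Sum this over $t,2t,4t,\dots$.

(c) By (P3), the elements contributing at $\xi$ can be divided into at most $LN$ sequences, in each of which the level increases by at least $L$ at each step. Consider one such sequence $x_1,x_2,\dots$. Let $p_j$ be the mass of the branch of $x_j$ containing $\xi$, let $p_j'$ be the mass of its other branch, and put $p_0=\|\tau\|$. By (P4), $p_{j-1}\ge p_j+p_j'$. Therefore
$$\varphi_{x_j}(\xi)=\min\{1,p_j'/p_j\}\le\log_2(1+p_j'/p_j)\le\log_2(p_{j-1}/p_j).$$
The sum telescopes, and every $p_j$ is at least $t$.

(d) Consider the Haar functions
$$\theta_x=\sqrt{q(x)}\left(\frac{\mathbf 1_{D_x^0}}{\tau(D_x^0)}-\frac{\mathbf 1_{D_x^1}}{\tau(D_x^1)}\right).$$
They have integral zero and satisfy $\|\theta_x\|_2^2\le2$. If $r(y)\ge r(x)+L$, then $\theta_x$ is constant on the support of $\theta_y$ by (P4), so the two are orthogonal.

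For finitely supported real coefficients $c_x$, put $S_l=\sum_{r(x)=l}c_x\theta_x$. By (P3) and Cauchy–Schwarz, $\|S_l\|_2^2\le2N\sum_{r(x)=l}c_x^2$. Grouping the levels by residue modulo $L$ gives
$$\Big\|\sum_xc_x\theta_x\Big\|_2^2\le L\sum_l\|S_l\|_2^2\le2LN\sum_xc_x^2.$$
By duality, $\sum_x|\langle J,\theta_x\rangle|^2\le2LN\|J\|_2^2$. This is (d). ∎

## 4. Invariant means force full growth

**Theorem 4.1.** *For every length function on $G$ there is $\lambda\ge0$ with the following property. If $Z$ is a $G$-set with an invariant mean and $s>\sup_p\delta(G_p)$, then*
$$\#B_R\le32LN\,e^{s(R+2\lambda)}\qquad\text{for all }R\ge0.$$

*Proof.* Put $F=\{f_0,f_1,b^{-1}f_0,b^{-1}f_1\}$ and $g_j=f_1^jw$ for $1\le j\le16$. Let $\lambda$ be the largest of the numbers $|fg_j^{-1}|$ with $f\in F$ and $1\le j\le 16$. By (P1), the sets $g_j(G\setminus D)\subset f_1^jf_0D$ are pairwise disjoint.

Let $\mathfrak m$ be the invariant mean. Identify each orbit in $Z$ with a coset space, so that each $p\in Z$ is a left coset of a stabilizer. Define
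$$\tau_p(A)=\sum_{y\in p\cap A}e^{-s|y|},\qquad u(p)=\|\tau_p\|.$$
By the choice of $s$ we have $0<u(p)<\infty$. The triangle inequality gives
$$e^{-s|g|}\tau_p(A)\le\tau_{gp}(gA)\le e^{s|g|}\tau_p(A).\tag{4.1}$$

The sets $Z_j=\{p:\tau_p(g_jD)<u(p)/2\}$ are pairwise disjoint, so some $j$ has $\mathfrak m(Z_j)\le1/16$. Call $p$ *good* if $g_jf^{-1}p\notin Z_j$ for every $f\in F$. The good points have mean at least $3/4$. By (4.1), every good $p$ satisfies
$$\tau_p(fD)\ge\tfrac12e^{-2s\lambda}u(p)\qquad(f\in F).\tag{4.2}$$

For $x\in G$ let $A_x=\{p:u(x^{-1}p)\ge u(p)\}$. Since $A_x\cup xA_{x^{-1}}=Z$, we have $\mathfrak m(A_x)+\mathfrak m(A_{x^{-1}})\ge1$. As $B_R$ is symmetric,
$$\sum_{x\in B_R}\mathfrak m\{p\in A_x:x^{-1}p\text{ is good}\}\ge\left(\tfrac12-\tfrac14\right)\#B_R.$$
So there is a single $p$ such that, for at least $\#B_R/4$ elements $x\in B_R$, the point $x^{-1}p$ is good and $u(x^{-1}p)\ge u(p)$.

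For each such $x$ choose $x^+\in\{x,xb^{-1}\}\cap G^+$. This gives at least $\#B_R/8$ distinct elements $x^+$. Both branches of $x^+$ have the form $xfD$ with $f\in F$. By (4.1) and (4.2),
$$\tau_p(xfD)\ge e^{-sR}\tau_{x^{-1}p}(fD)\ge\tfrac12e^{-s(R+2\lambda)}u(p).$$
Lemma 3.1(b), applied to $\tau_p$, gives $\#B_R/8\le4LNe^{s(R+2\lambda)}$. ∎

Thus $\delta\le s$ whenever $s>\sup_p\delta(G_p)$, which proves Theorem A(1). If $\delta<\infty$, take $Z$ to be a point and let $s$ decrease to $\delta$. This gives
$$\#B_R\le Ce^{\delta R}.\tag{4.3}$$

## 5. Twisted Poincaré sums are sublinear

For a unitary representation $\pi$ and $\alpha\in\ell^1(G)$, write $\pi(\alpha)=\sum_x\alpha(x)\pi(x)$. Now fix a nonempty $G$-set $Z$, let $\pi$ be the permutation representation on $\ell^2(Z)$, and put
$$P_R(s)=\sum_{x\in B_R}e^{-s|x|}\pi(x).$$
The matrices $\pi(x)$ have nonnegative entries, so
$$0\le\alpha\le\beta\quad\Longrightarrow\quad\|\pi(\alpha)\|\le\|\pi(\beta)\|.\tag{5.1}$$

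**Theorem 5.1.** *For every length function with $\delta<\infty$, if $Z$ has no invariant mean then $\|P_n(\delta)\|=o(n)$.*

If $e^{-\delta R}\#B_R\to0$, then $\sum_{x\in B_n}e^{-\delta|x|}=o(n)$ and the theorem follows. Since $G=G^+\cup G^+b$, we may therefore assume throughout this section that, for some $c_1>0$,
$$\#(G^+\cap B_R)\ge c_1e^{\delta R}\quad\text{for arbitrarily large }R.\tag{5.2}$$

Following Patterson, consider for $s>\delta$ the probability measure on $G$ with weights proportional to $e^{-s|x|}$. Let $\nu$ be a weak-$*$ limit of these measures on $\Omega$ along a sequence $s\downarrow\delta$. Then
$$e^{-\delta|g|}\nu(A)\le\nu(gA)\le e^{\delta|g|}\nu(A)\tag{5.3}$$
for clopen sets $A$, and hence for all Borel sets. As $\Omega=D\cup w^{-1}D$, every translate of $D$ has positive measure.

In the rest of this section, $q$, $\Lambda_x$ and $\varphi_x$ refer to $\tau=\nu$. With $c_0=\min_i\nu(f_iD)>0$, we have
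$$q(x)\ge c_0e^{-\delta|x|}\qquad(x\in G^+).\tag{5.4}$$
By Lemma 3.1(c) and integration, there is $C$ such that for all $\xi\in\Omega$ and $R\ge0$,
$$\sum_{x\in G^+\cap B_R}\varphi_x(\xi)\le C(R+1),\qquad\sum_{x\in G^+\cap B_R}q(x)\le C(R+1).\tag{5.5}$$

### Equivariant maps are constant

**Lemma 5.2.** *Let $\rho$ be a unitary representation of $G$ on a Hilbert space $\mathcal H$. Suppose that $V\in L^1(\Omega,\nu;\mathcal H)$ satisfies $V(g\xi)=\rho(g)V(\xi)$ almost everywhere, for each $g\in G$. Then $V$ is almost everywhere constant.*

*Proof.* Fix $\epsilon>0$ and a locally constant $W:\Omega\to\mathcal H$ with $\int\|V-W\|\,d\nu<\epsilon$. The constants $C_1,C_2,C_3$ below do not depend on $\epsilon$.

The function $W$ depends on finitely many coordinates. By (P2), there is $l$ such that $W$ is constant on $xD$ whenever $x\in G^+$ and $r(x)\ge l$. By (P3) and (5.4),
$$c_0\sum_{x\in G^+,\ r(x)<l}e^{-\delta|x|}\le\sum_{x\in G^+,\ r(x)<l}q(x)\le Nl.$$
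Since this series converges and $\delta>0$, only $o(e^{\delta R})$ elements of $G^+\cap B_R$ have level less than $l$.

Put $C_1=8LN/c_1$. By Lemma 3.1(b), at most $c_1e^{\delta R}/4$ elements have $q(x)\ge C_1e^{-\delta R}$. Hence, for a large $R$ as in (5.2), at least $c_1e^{\delta R}/2$ elements $x\in G^+\cap B_R$ satisfy
$$r(x)\ge l,\qquad c_0e^{-\delta R}\le q(x)<C_1e^{-\delta R}.$$
By Lemma 3.1(a), the corresponding sets $\Lambda_x$ overlap with multiplicity bounded in terms of $LN$ and $C_1/c_0$. So one of them satisfies
$$\int_{\Lambda_x}\|V-W\|\,d\nu\le C_2\,\epsilon\,e^{-\delta R}.$$

Write $\Lambda_x=yD$ with $y=xf_i$, and let $v$ be the value of $W$ on this set. Equivariance and (5.3) give
$$\int_D\|V-\rho(y)^{-1}v\|\,d\nu=\int_D\|V(y\xi)-v\|\,d\nu(\xi)\le e^{\delta|y|}\int_{yD}\|V-v\|\,d\nu\le C_3\epsilon.$$
As $\epsilon$ is arbitrary, $V$ is almost everywhere constant on $D$. By equivariance, it is also almost everywhere constant on $w^{-1}D$. By (P1), these two sets cover $\Omega$ and both contain $w^{-1}f_1D$, which has positive measure. So the two constants agree. ∎

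### Almost equivariant averages

For $n\ge1$ put $\chi_n(x)=\max\{0,1-|x|/(2n)\}$. Define $v_n:\Omega\to\ell^1(G)$ by
$$v_n(\xi)=\frac1n\sum_{x\in G^+}\chi_n(x)\varphi_x(\xi)\,\mathbf 1_{\{x\}}.$$
By (5.5), $\|v_n(\xi)\|_1$ is bounded uniformly in $n$ and $\xi$. Let $G$ act on $\ell^1(G)$ by left translation.

**Lemma 5.3.** *For each $g\in G$,*
$$\int\|v_n(g\xi)-gv_n(\xi)\|_1\,d\nu(\xi)=O_g(n^{-1/2}).$$

*Proof.* We compare the term $x$ of $v_n(\xi)$ with the term $gx$ of $v_n(g\xi)$. If only one of $x,gx$ lies in $G^+$, that element has level at most $r(g)+2k$, by (P2). By (P3), all such terms together contribute $O_g(1/n)$ at each point.

Suppose that both $x$ and $gx$ lie in $G^+$. Both terms vanish unless $|x|\le2n+|g|$, and
$$|\chi_n(gx)\varphi_{gx}(g\xi)-\chi_n(x)\varphi_x(\xi)|\le|\varphi_{gx}(g\xi)-\varphi_x(\xi)|+\frac{|g|}{2n}\varphi_x(\xi).$$
After summing over $x$ and dividing by $n$, the last term contributes $O_g(1/n)$, by (5.5).

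To treat the remaining term, write $\nu(gA)=\int_AJ\,d\nu$. By (5.3), $\kappa^{-1}\le J\le\kappa$ with $\kappa=e^{\delta|g|}$. We have $\nu(D_{gx}^i)=J_x^i\,\nu(D_x^i)$, so $q(gx)$ lies between $q(x)J_x^0$ and $q(x)J_x^1$. Hence
$$\int|\varphi_{gx}(g\xi)-\varphi_x(\xi)|\,d\nu(\xi)=\sum_{i=0,1}\left|\frac{q(gx)}{J_x^i}-q(x)\right|\le2\kappa\,q(x)|J_x^0-J_x^1|.$$
By Cauchy–Schwarz, (5.5) and Lemma 3.1(d), the total contribution of these terms is at most
$$\frac{2\kappa}n\Big(\sum_{x\in G^+\cap B_{2n+|g|}}q(x)\Big)^{1/2}\Big(\sum_{x\in G^+}q(x)|J_x^0-J_x^1|^2\Big)^{1/2}=O_g(n^{-1/2}).\qquad∎$$

Put $m_n=\int v_n\,d\nu\in\ell^1(G)$. Explicitly, $m_n(x)=2\chi_n(x)q(x)/n$ on $G^+$, and $m_n=0$ elsewhere.

**Lemma 5.4.** *For each $g\in G$, we have $\|(\pi(g)-1)\pi(m_n)\|\to0$.*

*Proof.* Otherwise there are $g_0\in G$, $c>0$, integers $n_j\to\infty$ and unit vectors $\psi_j$ with
$$\|(\pi(g_0)-1)\pi(m_{n_j})\psi_j\|\ge c.\tag{5.6}$$
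The functions $V_j(\xi)=\pi(v_{n_j}(\xi))\psi_j$ are uniformly bounded. By Lemma 5.3, for every $g$,
$$\int\|V_j(g\xi)-\pi(g)V_j(\xi)\|\,d\nu(\xi)\to0.\tag{5.7}$$

Let $\mathcal H$ be the ultrapower of $\ell^2(Z)$ along a nonprincipal ultrafilter. Its elements are classes $[u_j]$ of bounded sequences, and the norm is the ultralimit of $\|u_j\|$. It is a Hilbert space, with the unitary representation $\rho(g)[u_j]=[\pi(g)u_j]$. The formula
$$Tf=\Big[\int fV_j\,d\nu\Big]$$
defines a bounded operator $T:L^1(\nu)\to\mathcal H$. By the Radon–Nikodym property of Hilbert spaces [DU, Chapter III], there is a bounded strongly measurable $V:\Omega\to\mathcal H$ such that $Tf=\int fV\,d\nu$ for all $f$.

For $f\in L^\infty(\nu)$, let $f^g$ be the density of $g_*(f\nu)$ with respect to $\nu$. By (5.7),
$$\int f(\xi)V(g\xi)\,d\nu(\xi)=Tf^g=\Big[\int f(\xi)V_j(g\xi)\,d\nu(\xi)\Big]=\rho(g)Tf.$$
As $f$ is arbitrary, $V(g\xi)=\rho(g)V(\xi)$ almost everywhere. By Lemma 5.2, $V$ is constant. Its value $T1=[\pi(m_{n_j})\psi_j]$ is therefore $\rho$-invariant. This contradicts (5.6). ∎

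*Proof of Theorem 5.1.* If $\ell^2(Z)$ had a sequence of almost invariant unit vectors $u_j$, a weak-$*$ cluster point of $|u_j|^2$ in $\ell^\infty(Z)^*$ would be an invariant mean. So there are a finite set $S\subset G$ and $C>0$ such that
$$\|u\|\le C\max_{g\in S}\|\pi(g)u-u\|\qquad(u\in\ell^2(Z)).$$
Lemma 5.4 now gives $\|\pi(m_n)\|\to0$.

By (5.4), $m_n(x)\ge c_0e^{-\delta|x|}/n$ on $G^+\cap B_n$. Hence, by (5.1), the operator $P_n^+=\sum_{x\in G^+\cap B_n}e^{-\delta|x|}\pi(x)$ has norm $o(n)$. Finally, $G=G^+\cup G^+b$ and (5.1) give
$$\|P_n(\delta)\|\le(1+e^{\delta|b|})\,\|P^+_{\lceil n+|b|\rceil}\|=o(n).\qquad∎$$

## 6. The exponential gap

Assume now the hypotheses of Theorem A. Fix $K$ with $\delta(E_K)<\delta$ and write $E=E_K$. Changing the base point changes $|\cdot|$ by a bounded amount and does not affect our conclusions, so we assume $o\in K$. Fix an integer $\Delta\ge4\operatorname{diam}K$.

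**Lemma 6.1.** *For every $z\in G$ and $t\in[0,|z|]$, there is a factorization $z=xhy$ with $h\in E$ and*
$$|x|+|h|+|y|\le|z|+\Delta,\qquad|x|-\Delta\le t\le|x|+|h|+\Delta.$$

*Proof.* Let $\gamma$ be a geodesic in $X$ from $o$ to $zo$. The set $GK$ is closed, by properness. Let $t_-\le t\le t_+$ be the nearest times on either side of $t$ at which $\gamma$ lies in $GK$. Choose $x,h$ with $\gamma(t_-)\in xK$ and $\gamma(t_+)\in xhK$, and put $y=(xh)^{-1}z$. Then $h\in E$. The lengths $|x|$, $|h|$, $|y|$ differ from $t_-$, $t_+-t_-$, $|z|-t_+$ by at most $\operatorname{diam}K$, $2\operatorname{diam}K$, $\operatorname{diam}K$ respectively. ∎

Fix $s_0$ with $\delta(E)<s_0<\delta$, and put
$$Q=e^{\delta\Delta}\sum_{h\in E}(|h|+2\Delta+1)e^{-s_0|h|}<\infty.$$

**Lemma 6.2.** *Let $Z$ be any nonempty $G$-set. If $\|P_{n+3\Delta}(\delta)\|\le n/(4Q)$ for some integer $n\ge1$, then $\sup_R\|P_R(s)\|<\infty$ for some $s\in(0,\delta)$.*

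*Proof.* Put $n'=n+3\Delta$ and $s=\max\{s_0,\delta-(\log2)/n'\}$. By (5.1),
$$\|P_{n'}(s)\|\le2\|P_{n'}(\delta)\|\le\frac n{2Q}.$$
For $|z|>n'$, apply Lemma 6.1 at the $n$ times $t=2\Delta+1,\dots,2\Delta+n$. Each resulting factorization has $|x|\le n'$. It also has $|x|+|h|\ge\Delta$, and hence $|y|\le|z|$. A given triple $(x,h,y)$ arises for at most $|h|+2\Delta+1$ values of $t$. So for $n'<|z|\le R$,
$$e^{-s|z|}\le\frac{e^{\delta\Delta}}n\sum_{\substack{xhy=z\\x\in B_{n'},\ h\in E,\ y\in B_R}}(|h|+2\Delta+1)\,e^{-s(|x|+|h|+|y|)}.$$
Using (5.1) again,
$$\|P_R(s)\|\le\|P_{n'}(s)\|+\frac Qn\|P_{n'}(s)\|\,\|P_R(s)\|\le\frac n{2Q}+\frac12\|P_R(s)\|.$$
Thus $\|P_R(s)\|\le n/Q$ for every $R$. ∎

*Proof of Theorem A.* Part (1) was proved in §4. If $Z$ has no invariant mean, Theorem 5.1 shows that Lemma 6.2 applies for large $n$. With the resulting $s<\delta$,
$$\#\{x\in B_R:xp=p'\}\le e^{sR}\langle P_R(s)\mathbf 1_{\{p\}},\mathbf 1_{\{p'\}}\rangle\le Ce^{sR}.$$
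This is (2). The equivalence for a subgroup $H$ is the case $Z=G/H$, since conjugate subgroups have the same exponent. ∎

*Proof of Theorem B.* The upper bound is (4.3). For the lower bound, take $Z$ to be a point. The conclusion of Lemma 6.2 is then false, so
$$\sum_{x\in B_{n+3\Delta}}e^{-\delta|x|}>\frac n{4Q}\qquad\text{for every }n\ge1.$$
It follows that $\limsup_Re^{-\delta R}\#B_R>0$.

Fix $t>0$. Let $I_t$ be the set of pairs $(x,h)\in G\times E$ with $t-\Delta-|h|\le|x|\le t+\Delta$. Lemma 6.1 gives
$$\#B_R\le\#B_t+\sum_{(x,h)\in I_t}\#B_{R+\Delta-|x|-|h|}.$$
Apply (4.3), divide by $e^{\delta R}$, and take the upper limit as $R\to\infty$. This yields $c>0$, independent of $t$, with
$$\sum_{(x,h)\in I_t}e^{-\delta(|x|+|h|)}\ge c.$$
By (4.3), the terms with a given $h$ sum to at most $C(|h|+2\Delta+1)e^{-\delta|h|}$, and this is summable over $E$. So there is a finite set $E_0\subset E$, independent of $t$, whose terms contribute at least $c/2$. Hence
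$$c/2\le\#E_0\cdot\#B_{t+\Delta}\cdot e^{-\delta(t-\Delta)}$$
for all $t>0$. This is the lower bound. ∎

## 7. Proofs of the corollaries

Let $\ell(g)=\inf_{p\in X}d_X(p,gp)$. When $X$ is the universal cover of a closed manifold, $\ell(g)$ is the minimal length in the free homotopy class of $g$. Corollary C therefore follows from Theorem A and the next proposition, applied to $\pi_1(M')$ and to $\pi_1(M)$.

**Proposition 7.1.** *Suppose the action on $X$ is cocompact and $H$ is normal in $G$. Let $c_H(R)$ be the number of $G$-conjugacy classes in $H$ with $\ell\le R$. Then $\limsup_R\frac1R\log c_H(R)=\delta(H)$.*

*Proof.* By cocompactness, each such class meets $B_{R+C}$ for a fixed $C$. This gives the upper bound. For the lower bound we may assume that $H$ is infinite, and choose $b,w,f_0,f_1\in H$.

Call $h\in H$ *reduced* if $h=yf_0$ with $yD\subset D$. Since $\ell(h)\le|h|$, it suffices to prove the following two claims.

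*Claim 1: the set of reduced elements has exponent $\delta(H)$.* Given $x\in H$, choose $x^+\in\{x,xb^{-1}\}\cap G^+$. The elements $x^+f_0^j$, for $0\le j\le N(2k+1)$, lie in $G^+$ and have strictly nested branches $x^+f_0^{j+1}D$. By (P3), one of them, say $x'$, has level greater than $2k$. By (P2), $x'D$ lies in $D$ or in its complement. So $x'f_0$ or $wx'f_0$ is reduced. We have multiplied $x$ on each side by elements of a fixed finite set, and the claim follows.

*Claim 2: for $R\ge1$, each conjugacy class contains $O(R)$ reduced elements of $B_R$, with a uniform constant.* Let $h_1,\dots,h_M\in B_R$ be distinct, reduced and conjugate. Put $h=h_1$ and write $h_i=y_if_0=g_i^{-1}hg_i$.

For fixed $i$, the elements $h_i^jy_i$ with $j\ge0$ lie in $G^+$, because $1\notin D$. Their branches $h_i^{j+1}D$ are strictly nested, so their levels tend to infinity by (P3). In particular $r(h^j)\to\infty$. Consecutive elements $h_i^jy_i$ differ by right multiplication by $f_0y_i$. By the Švarc–Milnor lemma, $r(f_0y_i)\le CR$ for a uniform $C$.

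Thus, for a sufficiently large $l$, we can choose for each $i$ an element $x_i=g_ih_i^{j_i}y_i$ with level in $[l,l+CR]$, and $x_i\in G^+$ by (P2). The $x_i$ are distinct, because $x_i^{-1}hx_i=f_0y_i$.

Fix $z_0\in D$. The branch $x_if_0D=g_ih_i^{j_i+1}D$ contains $h^mg_iz_0$ for all $m>j_i$. This branch is a cut, the distance $d(h^m,h^mg_iz_0)$ does not depend on $m$, and $r(h^m)\to\infty$. So the branch contains $h^m$ for all large $m$. The $M$ branches therefore have a common point, and (P3) gives $M\le N(CR+1)$. ∎

*Proof of Corollary D.* If (FM) fails, apply Theorem A(1) to a countable $G$-set with an invariant mean and no finite orbit. Its stabilizers have infinite index, so there is no growth gap.

If (FM) holds, choose infinite-index subgroups $H_j$ whose exponents tend to the supremum. The set $\bigsqcup_jG/H_j$ has no finite orbit, and hence no invariant mean. Theorem A(2) gives the gap.

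Finally, $\mathrm{Out}(F_n)$ has property (T) for $n\ge5$, because $\mathrm{Aut}(F_n)$ does [KNO, KKN]. ∎

*Proof of Corollary E.* The action on Teichmüller space with the Teichmüller metric is SPR. This follows from [EMR, Theorem 1.7], as observed in [ACT, §10]. So Theorem A applies to both kinds of action.

Let $(H_j)$ be any sequence of subgroups whose images $\bar H_j$ have infinite index in $\mathrm{Sp}(2g,\mathbb Z)$. An invariant mean on $\bigsqcup_jG/H_j$ would push forward to one on $\bigsqcup_j\mathrm{Sp}(2g,\mathbb Z)/\bar H_j$. The latter set has no finite orbit, so this would contradict property (T) for $\mathrm{Sp}(2g,\mathbb Z)$. By Theorem A(2), $\sup_j\delta(H_j)<\delta$. As the sequence is arbitrary, the gap is uniform. ∎

*Proof of Corollary F.* Ding and Yang [DY2, §1.2] prove that the number of conjugacy classes meeting $B_n$ is comparable to $\#B_n/n$. They deduce that the conjugacy growth series is transcendental whenever the word metric has purely exponential growth. By Theorem B, this hypothesis always holds. ∎
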